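# Flowing to minimal surfaces in CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Teichmüller harmonic map flow for equivariant maps from a closed surface into an arbitrary complete CAT(0) space, and we prove that its solutions are unique. A geodesic of the domain cannot collapse in finite time if its holonomy satisfies a simple displacement condition. This gives global solutions for compact locally CAT(0) targets, $\mathbb R$-trees and discrete Euclidean buildings. For compact targets the systole decays no faster than $e^{-(2+\varepsilon)t}$, with an exponent that is independent of all the data, and the flow decomposes any initial map into minimal surfaces without loss of energy.

## 1. Introduction

Let $M$ be a closed oriented surface of genus $\gamma\ge2$, with universal cover $\tilde M$ and deck group $\Gamma$. Let $(X,d)$ be a complete CAT(0) space, not necessarily locally compact, and let $\alpha:\Gamma\to\mathrm{Isom}(X)$ be a homomorphism. We write $W$ for the set of $\alpha$-equivariant maps $u:\tilde M\to X$ that are locally of class $W^{1,2}$ in the sense of Korevaar and Schoen [KS]. Such a map has a pull-back tensor $\pi_u$, which is an integrable symmetric tensor on $M$. For a metric $g$ on $M$ we set
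$$e(u,g)=\tfrac12\operatorname{tr}_g\pi_u,\qquad E(u,g)=\int_Me(u,g)\,dv_g,\qquad k(u,g)=\pi_u-e(u,g)g .$$
The tensor $2k$ is the real part of the Hopf differential. By a minimal surface we mean a map that is harmonic and weakly conformal, the latter meaning $k=0$.

For fixed $g$, the gradient flow of $E$ was constructed by Mayer [Ma] and Jost [Jo]. Its Lipschitz regularity was obtained recently by Lin, Segatti, Sire and Wang [LSSW] and by Zhang and Zhu [ZZ]. This flow looks for harmonic maps, which in general are not conformal. For smooth targets, Rupflin and Topping [RT1] reach minimal surfaces by letting the metric move as well. Their *Teichmüller harmonic map flow* is
$$\partial_tu=\tau_g(u),\tag{1.1a}$$
$$\partial_t g=\tfrac{\eta^2}{2}P_g(\pi_u).\tag{1.1b}$$
Here $\eta>0$ is a constant and $g$ lies in the set $\mathcal M_{-1}$ of smooth hyperbolic metrics. The operator $P_g$ is the $L^2$-orthogonal projection onto the space $H(g)$ of trace-free, divergence-free symmetric tensors, extended to $L^1$.

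The analysis of (1.1) rests on the equation for $u$ in an ambient Euclidean space and on $H^2$ estimates, neither of which is at our disposal for a general $X$. Minimal surfaces in metric spaces have instead been found by minimisation, see for example [SW]. To our knowledge it has remained open whether (1.1) can be solved for singular targets, even for a short time. Our main result solves this problem. We denote by $\ell(g)$ the systole of $(M,g)$, and we call $\sigma\in\Gamma$ *simple* if it represents a simple closed geodesic.

**Theorem 1.1.** *Let $(u_0,g_0)\in W\times\mathcal M_{-1}$ with $E(u_0,g_0)\le E_0$, where $E_0>0$. Then (1.1) has a unique maximal weak solution $(u,g)$ with these initial data. It is defined on an interval $[0,T)$ with $T>0$ and has the following properties.*

*(i) For all $t<T$,*
$$E(u(t),g(t))+\int_0^t\big(\|\partial_tu\|_{L^2}^2+\eta^{-2}\|\partial_tg\|_{L^2}^2\big)=E(u_0,g_0).\tag{1.2}$$

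*(ii) If $T<\infty$, then $\ell(g(t))\to0$ as $t\nearrow T$.*

*(iii) If $\alpha(\sigma)$ is tame for every simple $\sigma$, then $T=\infty$.*

*(iv) If $\alpha(\sigma)$ is $K$-tame for every simple $\sigma$, with the same $K$, then for every $\varepsilon>0$ there is $c=c(\varepsilon,K,\eta,E_0)>0$ such that*
$$\ell(g(t))\ge c\,\min\{1,\ell(g_0)\}^2\,e^{-(2+\varepsilon)t}\qquad\text{for all }t\ge0 .$$

The notions used in this statement are as follows. A curve $g:[0,T)\to\mathcal M_{-1}$ is *horizontal* if it is locally Lipschitz with values in every $C^m$ and $\dot g(t)\in H(g(t))$ for almost every $t$. Its area form $dv$ is then independent of $t$, and so is the distance
$$D(u,v)=\Big(\int_Md^2(u,v)\,dv\Big)^{1/2}$$
between equivariant maps.

**Definition 1.2.** A *weak solution* of (1.1) consists of a horizontal curve $g$ and a $D$-continuous curve $u:[0,T)\to W$ of locally bounded energy, such that (1.1b) holds for almost every $t$ and
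$$\tfrac12D^2(u(t),v)-\tfrac12D^2(u(s),v)\le\int_s^t\big[E(v,g(r))-E(u(r),g(r))\big]\,dr\tag{1.3}$$
for all $v\in W$ and all $0\le s\le t<T$.

Inequality (1.3) is the usual metric formulation of (1.1a). If $X$ is a Hadamard manifold, classical solutions satisfy it because $E$ is convex along geodesic homotopies. By uniqueness they agree with our solutions.

**Definition 1.3.** Let $K\ge1$. An isometry $a$ of $X$ is *$K$-tame* if one of the following holds:

- $d(x,ax)\ge1/K$ for all $x$;
- $a$ has a fixed point, and $d(x,\operatorname{Fix}a)\le K\,d(x,ax)$ for all $x$.

It is *tame* if it is $K$-tame for some $K$.

**Remark 1.4.** An isometry of finite order $n$ is $n$-tame, since it fixes the circumcentre of each orbit. The elements of a group acting properly and cocompactly on $X$ are therefore tame with a uniform constant, by [BH, II.2.8 and II.6.10]. So (iii) and (iv) apply to all maps into compact locally CAT(0) spaces.

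All isometries of a complete $\mathbb R$-tree are tame. So are all automorphisms of a discrete Euclidean building, by [Br] and [Ro], and all semisimple isometries of a Hadamard manifold, by comparison with the tangent space at the nearest fixed point.

Our second result describes the limit of the flow.

**Theorem 1.5.** *Suppose that $X$ is the universal cover of a compact locally CAT(0) length space $N=X/G$ and that $\alpha(\Gamma)\subset G$. Regard the maps $u(t)$ of Theorem 1.1 as maps $M\to N$. Then there are times $t_n\to\infty$, a complete hyperbolic surface $(\Sigma,h)$ of finite area, possibly disconnected, and diffeomorphisms $f_n$ from $\Sigma$ onto the complement of at most $3\gamma-3$ disjoint simple closed geodesics of $(M,g(t_n))$, such that the following hold.*

*(i) $f_n^*g(t_n)\to h$ smoothly locally. The removed geodesics have lengths tending to zero and belong to $\ker\alpha$.*

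*(ii) The maps $u(t_n)\circ f_n$ converge in $L^2_{loc}$ to a map $u_\infty$, and their pull-back tensors converge in $L^1_{loc}$ to $\pi_{u_\infty}$.*

*(iii) The map $u_\infty$ extends to a Lipschitz, weakly conformal harmonic map on the closed surface $\hat\Sigma$ obtained by filling in the punctures.*

*(iv) $\lim_{t\to\infty}E(u(t),g(t))=E(u_\infty,h)$, which is the area of $u_\infty$.*

Some components may be mapped to points. If $\ker\alpha$ contains no simple element, no geodesic is removed and the limit is a non-constant minimal surface of genus $\gamma$.

For smooth closed targets, existence and uniqueness up to the first degeneration are due to Rupflin [Ru]. We use her observation that $P_g$ is Lipschitz in $g$ as an operator on $L^1$. The closest predecessor of parts (iii) and (iv) of Theorem 1.1 is the theorem of Rupflin and Topping [RT3] that no collar pinches in finite time if the smooth closed target supports no bubbles. They remark that their proof extends to certain noncompact and twisted settings. We follow their strategy of controlling a weighted energy by its angular part. Their estimates yield an exponential bound whose rate depends on the target and on the energy, so the universal rate in (iv) is new also for smooth targets of nonpositive curvature. The smooth counterpart of Theorem 1.5 is contained in [RT1, RTZ, HRT, RT3].

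**Remark 1.6.** We do not decide whether a curve whose holonomy is not tame, for instance parabolic, can pinch in finite time. Nor do we claim that the exponent $2$ is optimal.

**Outline of the paper.** Section 2 collects estimates for horizontal curves. In Section 3 we solve (1.3) along a given curve of metrics. We show that the pull-back tensor of the solution depends in a Lipschitz way on that curve, and that the solution is stationary under variations of space-time. The first fact leads to existence and uniqueness in Section 4. The second is combined in Section 5 with a comparison argument, which replaces the $\varepsilon$-regularity theory used in [RT3], to prevent pinching. Section 6 proves Theorem 1.5. The standard facts (S1)–(S4) on Sobolev maps that we use are stated in the appendix.

## 2. Horizontal curves

From now on $\|\cdot\|$ denotes the $L^2(M,g)$ norm. We first describe the horizontal curves near a given metric by a control $\xi$ with values in $\mathbb R^{6\gamma-6}$.

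**Lemma 2.1.** *Let $g_*\in\mathcal M_{-1}$. There are constants $r_0,C>0$ and a smooth family of hyperbolic metrics $\bar g_y$, $y\in\mathbb R^{6\gamma-6}$, $|y|\le2r_0$, with $\bar g_0=g_*$. The metrics with $|y|<r_0$ cover a neighbourhood of $[g_*]$ in moduli space, and the following holds for each $|y_0|\le r_0$.*

*Every $\xi\in L^\infty([0,\delta],\mathbb R^{6\gamma-6})$ with $\int|\xi|\le r_0$ determines a horizontal curve $g^\xi$ starting at $\bar g_{y_0}$ and bases $(h^\xi_a(t))$ of $H(g^\xi(t))$, such that $\dot g^\xi=\sum\xi^ah_a^\xi$ and:*

*(a) $C^{-1}g_*\le g^\xi\le Cg_*$ and $|h^\xi_a|\le C$, and the inverse of the Gram matrix of $(h_a^\xi)$ is bounded by $C$;*

*(b) for two controls $\xi,\zeta$,*
$$\|g^\xi(t)-g^\zeta(t)\|_{C^0}+\sum_a\|h_a^\xi(t)-h_a^\zeta(t)\|_{C^0}\le C\int_0^t|\xi-\zeta|;$$

*(c) every horizontal curve starting at $\bar g_{y_0}$ is of the form $g^\xi$ for a short time.*

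*Proof.* Let $(\bar g_y)$ parametrise a small slice through $g_*$ tangent to $H(g_*)$, as in [Tr, §2.4]. Decompose
$$\partial_{y^a}\bar g_y=h_a(y)+L_{Z_a(y)}\bar g_y,\qquad h_a(y)\in H(\bar g_y).$$
There are no Killing fields, so $Z_a(y)$ is the unique solution of an invertible elliptic system and depends smoothly on $y$. For small $r_0$ the $h_a(y)$ form a basis of $H(\bar g_y)$.

Put $y(t)=y_0+\int_0^t\xi$ and let $f_t$ solve $\dot f_t=-\sum\xi^aZ_a(y(t))\circ f_t$ with $f_0=\mathrm{id}$. Define $g^\xi=f_t^*\bar g_{y(t)}$ and $h^\xi_a=f_t^*h_a(y(t))$. Then $\dot g^\xi=\sum\xi^ah_a^\xi$. Gronwall's lemma, applied to $f_t$ and its spatial derivatives, gives (a), (b) and the Lipschitz continuity of $g^\xi$ in every $C^m$.

For (c) we use the slice theorem [Tr, Theorem 2.4.3]. It states that for $s>3$ the map $(y,F)\mapsto F^*\bar g_y$, defined for $H^{s+1}$ diffeomorphisms $F$ near the identity, is a diffeomorphism onto a neighbourhood of $g_*$ among the hyperbolic $H^s$ metrics. A horizontal curve is thus initially of the form $F_t^*\bar g_{y(t)}$, with $y$ and $F$ Lipschitz. The Lie derivative part of its velocity vanishes, which forces $\dot F_t=-\sum\dot y^aZ_a\circ F_t$. So the curve is $g^\xi$ with $\xi=\dot y$. ∎

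Let $p^\xi(t;\pi)$ be the coefficient vector of $P_{g^\xi(t)}\pi$ in the basis $(h^\xi_a(t))$. Parts (a) and (b) give the following version of [Ru, Lemma 2.9]:
$$|p^\xi(t;\pi)|\le C\|\pi\|_{L^1},\qquad|p^\xi(t;\pi)-p^\zeta(t;\pi)|\le C\|\pi\|_{L^1}\int_0^t|\xi-\zeta|.\tag{2.1}$$

We next consider a simple $\sigma$ whose geodesic has length $\ell=\ell_\sigma(g)\le\frac12$. On the annulus $\tilde M/\langle\sigma\rangle$ we have
$$g=dr^2+\rho^2d\theta^2=\rho^2(ds^2+d\theta^2),\qquad\rho=\ell\cosh r=\frac{\ell}{\cos\ell s},$$
where $\theta\in\mathbb R/\mathbb Z$ and $|s|<\frac{\pi}{2\ell}$. By the collar lemma [Bu], the region $\{\rho<2\}$ embeds in $M$, and we identify it with its image. Note that $|\nabla\rho|\le\rho$, and hence $|\partial_s\rho^{-1}|\le1$.

Any $h\in H(g)$ lifts to $\operatorname{Re}(\psi\,dz^2)$, with $\psi$ holomorphic in $z=s+i\theta$, and $|h|=\sqrt2\,\rho^{-2}|\psi|$. The mean of $\psi$ over the circles $\{s=\mathrm{const}\}$ is a constant $b=b(h)$.

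Finally let $d_\sigma(x)$ be the length of the geodesic loop at $x$ that goes once around the annulus, and put
$$R=2\sinh\frac{d_\sigma}{2}=\frac{2\sinh(\ell/2)}{\ell}\,\rho .$$
Thus $\rho\le R\le2\rho$ and $|\nabla R|\le R$. We use $R$ because its variation with $g$ is easy to compute.

Estimates of the following kind appear in [RTZ, RT3]. We include a proof since we need constants that do not depend on the genus.

**Lemma 2.2.** *The following hold with universal constants.*

*(a) $|b|\le C\ell^{3/2}\|h\|$, and $|h-\operatorname{Re}(b\,dz^2)|\le C\|h\|$ on $\{\rho\le1\}$.*

*(b) If $h=P_g\pi$, then*
$$|b|\le C\ell^3\Big(\int_M|\pi|\,dv+\int_{\{\rho<1\}}\rho^{-2}|\pi|\,dv\Big).$$

*(c) If $h=\dot g$, then $\dot\ell=-\operatorname{Re}b/(2\ell)$, and on $\{R\le1\}$*
$$\frac{\partial_tR}{R}=-\frac{\operatorname{Re}b}{2\rho^2}+O(\|\dot g\|).$$

*Proof.* (a) We have $\|h\|^2\ge2|b|^2\int_{\{\rho<2\ell\}}\rho^{-2}ds\ge|b|^2\ell^{-3}$.

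Coordinate discs of radius $\frac16$ centred on the two circles $\{\rho=\frac32\}$ lie in $\{1\le\rho\le2\}$. Hence $|\psi|\le C\|h\|$ on these circles. A point with $\rho\le1$ has $s$-distance at least $\rho^{-1}-\frac23$ from them. The Fourier expansion of $\psi$ therefore gives $|\psi-b|\le C\|h\|e^{-2\pi/\rho}\le C\|h\|\rho^2$.

(b) For $|c|=1$ let $h_c\in H(g)$ be the sum of the translates of $\operatorname{Re}(c\,dz^2)$ over the cosets of $\langle\sigma\rangle$. This is the classical Poincaré series dual to the length function [Ga]. It has one term for each lift $A$ of the geodesic, of norm $\sqrt2\rho_A^{-2}$, where $\rho_A=\ell\cosh\operatorname{dist}(\cdot,A)$.

The sets $\{\rho_A<2\}$ are disjoint, so a point $x\in\tilde M$ lies in at most one of them. For every other $A$, let $x_A$ be the point with $\rho_A=\frac32$ on the perpendicular from $x$ to $A$. The balls $B_{1/4}(x_A)\subset\{\rho_A<2\}$ are disjoint, and $\rho_A(x)\ge\frac34e^{\operatorname{dist}(x,x_A)}$. These terms therefore sum to at most $C\int_{\mathbb H^2}e^{-2\operatorname{dist}(x,\cdot)}<\infty$. Thus
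$$|h_c|\le C\big(1+\rho^{-2}1_{\{\rho<1\}}\big).$$
Unfolding the integral gives
$$\langle\pi,h_c\rangle_{L^2}=\langle h,h_c\rangle_{L^2}=2\operatorname{Re}(b\bar c)\int\rho^{-2}ds .$$
The last integral is a positive universal multiple of $\ell^{-3}$, and (b) follows.

(c) The length of a closed geodesic, or of a geodesic loop with fixed base point, has derivative $\frac12\int\dot g(\nu,\nu)$, where $\nu$ is the unit tangent. This gives the formula for $\dot\ell$.

Now consider the loop at a point $x$ with $R(x)\le1$. By convexity it lies in $\{\rho\le\rho(x)\}$. Along the loop $|r''|\le1$ and $r'$ has a zero, so $|r'|\le d_\sigma\le2\rho(x)$. Hence $\nu=\pm\rho^{-1}\partial_\theta+O(\rho(x))$ and $\rho=\rho(x)(1+O(\rho(x)))$. By (a),
$$\dot g(\nu,\nu)=-\rho(x)^{-2}\operatorname{Re}b+O\big(|b|/\rho(x)+\|\dot g\|\big).$$
Moreover $|b|/\rho\le|b|/\ell\le C\|\dot g\|$. The claim follows because $\partial_tR/R=(1+O(d_\sigma^2))\,\partial_td_\sigma/d_\sigma$. ∎

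## 3. The heat flow along a curve of metrics

In this section all metrics have the same area form $dv$ and satisfy $\Lambda^{-1}g_0\le g\le\Lambda g_0$. Let $g(t)$, $t\in[0,\delta]$, be a curve of such metrics that is right-continuous in $C^0$. A *heat flow along $g$* is a $D$-continuous curve $u:[0,\delta]\to W$ of bounded energy that satisfies (1.3).

Since the energy is lower semicontinuous, (1.3) implies that
$$\tfrac12\tfrac{d^+}{dt}D^2(u(t),v)\le E(v,g(t))-E(u(t),g(t))\tag{3.1}$$
for every $t<\delta$ and every $v\in W$. Here $\frac{d^+}{dt}$ is the upper right Dini derivative.

The key estimate controls pull-back tensors by the strict convexity of the energy. For minimisers this convexity underlies the uniqueness theorems of Mese [Me].

**Lemma 3.1.** *Let $u$ and $\tilde u$ be heat flows along $g$ and $\tilde g$, with $E(u(t),g_0),E(\tilde u(t),g_0)\le E_1$. Then, with $C=C(\Lambda)$,*
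$$D^2(u(t),\tilde u(t))+\frac1{CE_1}\int_0^t\|\pi_u-\pi_{\tilde u}\|_{L^1}^2\le D^2(u(0),\tilde u(0))+CE_1\int_0^t\|g-\tilde g\|_{C^0}^2 .$$

*Proof.* Write $\langle\cdot\rangle_\omega$ for the average over the $g$-unit vectors $\omega$ at a point. Then $e(u,g)=\langle|u_*\omega|^2\rangle_\omega$. Set
$$q_g(u,v)=\big\langle(|u_*\omega|-|v_*\omega|)^2\big\rangle_\omega .$$
The map $A\mapsto\langle|A(\omega,\omega)|\rangle_\omega$ is a norm on symmetric tensors. By the Cauchy–Schwarz inequality,
$$|\pi_u-\pi_v|\le C\,q_g(u,v)^{1/2}\big(e(u,g)+e(v,g)\big)^{1/2}.\tag{3.2}$$

Fix $t$ and let $m$ be the pointwise midpoint of $u=u(t)$ and $\tilde u=\tilde u(t)$. By (S4),
$$E(m,g)\le\tfrac12E(u,g)+\tfrac12E(\tilde u,g)-\tfrac14\int q_g(u,\tilde u),$$
and likewise for $\tilde g$. For all $t'$ we have
$$D^2(u(t'),\tilde u(t'))\le2D^2(u(t'),m)+2D^2(\tilde u(t'),m),$$
with equality at $t'=t$. We apply (3.1) with $v=m$ to both flows and obtain
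$$\begin{aligned}\tfrac{d^+}{dt}D^2(u,\tilde u)&\le4[E(m,g)-E(u,g)]+4[E(m,\tilde g)-E(\tilde u,\tilde g)]\\&\le\int(g^{ij}-\tilde g^{ij})(\pi_{\tilde u}-\pi_u)_{ij}\,dv-\int q_g(u,\tilde u)\,dv\\&\le C\|g-\tilde g\|_{C^0}\|\pi_u-\pi_{\tilde u}\|_{L^1}-\frac{1}{CE_1}\|\pi_u-\pi_{\tilde u}\|_{L^1}^2 .\end{aligned}$$
This holds for every $t$, the right-hand side is bounded, and $D^2(u,\tilde u)$ is continuous. We may therefore integrate, and Young's inequality gives the claim. ∎

**Lemma 3.2.** *If $g$ is horizontal and $u_0\in W$, there is a unique heat flow along $g$ starting at $u_0$. It satisfies*
$$E(u(t),g(t))\le E(u_0,g(0))\exp\int_0^t\|\dot g\|_{C^0(g)}.$$

*Proof.* Uniqueness follows from Lemma 3.1.

For existence we use the following theorem [Ma, Jo], see also [AGS, Theorem 4.0.4]. A convex lower semicontinuous function on a complete CAT(0) space generates, from each point of its domain, a continuous curve along which the function is non-increasing and the evolution variational inequality holds. By (S2) and (S4), this applies to $E(\cdot,g)$ for a fixed metric.

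Concatenating such curves gives a heat flow $u_n$ along $g_n(t)=g(\lfloor nt\rfloor/n)$. Since $|\frac d{dt}E(v,g(t))|\le\|\dot g\|_{C^0(g)}E(v,g(t))$ for fixed $v$, the energy $E(u_n(t),g_n(t))$ obeys the stated bound. By Lemma 3.1 the $u_n$ converge uniformly with respect to $D$. The bound and (1.3) pass to the limit by lower semicontinuity and Fatou's lemma. ∎

Although $u$ satisfies no equation, the conservation laws of the smooth flow remain valid. Inner variations of an elliptic regularisation are used in [LSSW]. Here we work directly with (1.3), which gives exact identities.

**Proposition 3.3.** *Let $u$ be a heat flow along a horizontal curve $g$. Then $u$ is a Sobolev map on $\tilde M\times(0,\delta)$. Let $\hat\pi$ be its pull-back tensor there, and write $|\partial_tu|^2=\hat\pi(\partial_t,\partial_t)$ and $j=\hat\pi(\partial_t,\cdot)|_{TM}$.*

*(a) For every Lipschitz function $w$ on $M\times[0,\delta]$ we have, in the sense of distributions,*
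$$\frac d{dt}\int we\,dv=\int\Big[(\partial_tw)e-\tfrac12w\langle\dot g,\pi_u\rangle-w|\partial_tu|^2-j(\nabla w)\Big]dv.\tag{3.3}$$

*(b) The function $\mathcal E(t)=E(u(t),g(t))$ is absolutely continuous on $[0,\delta]$.*

*(c) For almost every $t$ we have $\operatorname{div}_gk(u,g)=j$ weakly, and*
$$E(u(t),g(t))\le E(v,g(t))+\|\partial_tu(t)\|\,D(u(t),v)\qquad\text{for all }v\in W.\tag{3.4}$$

*Proof.* Taking $v=u(t)$ in (1.3) gives
$$\tfrac12D^2(u(t+\varepsilon),u(t))\le\int_0^\varepsilon[\mathcal E(t)-\mathcal E(t+r)+Cr]\,dr.\tag{3.5}$$
As $\mathcal E$ is bounded, the integral of the right-hand side over $t\in[0,\delta-\varepsilon]$ is at most $C\varepsilon^2$. So $u$ is an absolutely continuous curve with square integrable speed, and by (S3) it is a Sobolev map on space-time. By (S1), the spatial part of $\hat\pi$ is $\pi_{u(t)}$ and the speed of the curve is $\|\partial_tu(t)\|$, for almost every $t$. Now (3.4) follows from (3.1).

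Fix a compact interval $J\subset(0,\delta)$. Let $Y=w\partial_t+Z$ be a smooth vector field with compact support in the interior of $M\times J$, where $Z$ is tangent to $M$. Let $\varphi_\varepsilon$ be its flow, lifted to $\tilde M\times(0,\delta)$, and set $v_\varepsilon=u\circ\varphi_\varepsilon$. Then $v_\varepsilon(t)\in W$ for almost every $t$. We apply (1.3) on $[t,t+\varepsilon]$ with $v=v_\varepsilon(t)$, integrate over $t\in J$ and divide by $\varepsilon^2$.

By (S1), the left-hand side converges as $\varepsilon\searrow0$ to
$$\tfrac12\iint_{M\times J}\big[\hat\pi(Y-\partial_t,Y-\partial_t)-\hat\pi(Y,Y)\big]=\iint_{M\times J}\big[\tfrac12|\partial_tu|^2-\hat\pi(\partial_t,Y)\big].$$
The right-hand side is the sum of
$$\varepsilon^{-2}\int_J\int_0^\varepsilon\big[E(u(t),g(t+r))-\mathcal E(t+r)\big]\,dr\,dt$$
and
$$\varepsilon^{-2}\int_J\int_0^\varepsilon\big[E(v_\varepsilon(t),g(t+r))-E(u(t),g(t+r))\big]\,dr\,dt .$$
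As after (3.5), the first term is bounded by a constant that does not depend on $Y$ or $\varepsilon$.

For the second, regard $A_r=g^{-1}(t+r)\,dv\,dt$ as a Lipschitz contravariant tensor density on space-time. After a change of variables the term is the average over $r\in[0,\varepsilon]$ of
$$\tfrac12\iint\big\langle\hat\pi,\ \varepsilon^{-1}((\varphi_\varepsilon)_*A_r-A_r)\big\rangle .$$
These difference quotients are uniformly bounded, and they converge in $L^1$ to $-L_YA_0$, uniformly in $r\le\varepsilon$. Since $\hat\pi$ is integrable, the term converges to
$$\mathcal V(Y)=\iint\Big[\tfrac12w\langle\dot g,\pi_u\rangle+j(\nabla w)+\langle\pi_u,\nabla Z\rangle-e\,(\partial_tw+\operatorname{div}Z)\Big].$$

We have shown that the linear functional $Y\mapsto-\iint\hat\pi(\partial_t,Y)-\mathcal V(Y)$ is bounded from above. It therefore vanishes. Taking $w=0$ gives $\operatorname{div}k=j$. Taking $Z=0$ gives (3.3) for smooth $w$, and for Lipschitz $w$ by mollification.

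By (3.3) with $w=1$, the function $\mathcal E$ agrees almost everywhere with an absolutely continuous function $\bar{\mathcal E}$. Lower semicontinuity gives $\mathcal E\le\bar{\mathcal E}$ everywhere. Dividing (3.5) by $\varepsilon$ and letting $\varepsilon\searrow0$ gives $\bar{\mathcal E}(t)\le\mathcal E(t)$ for $t<\delta$. The endpoint $t=\delta$ is covered by extending $g$ as a constant curve and $u$ by Lemma 3.2. ∎

## 4. Existence and uniqueness of solutions

**Lemma 4.1.** *In the setting of Lemma 2.1 there is $\delta=\delta(g_*,\eta,E_0)>0$, independent of $X$ and $\alpha$, with the following property. If $|y_0|\le r_0$, $g_0=\bar g_{y_0}$ and $E(u_0,g_0)\le E_0$, then (1.1) has a weak solution on $[0,\delta]$ with initial data $(u_0,g_0)$. Any weak solution with these data agrees with it for a short time.*

*Proof.* For a control $\xi$ with $\int|\xi|\le r_0$, let $u^\xi$ be the heat flow along $g^\xi$ starting at $u_0$. By Lemmas 2.1 and 3.2 its energy is at most $CE_0$. The pair $(u^\xi,g^\xi)$ is a weak solution exactly when $\xi$ is a fixed point of
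$$\mathcal S(\xi)(t)=\tfrac{\eta^2}2\,p^\xi\big(t;\pi_{u^\xi(t)}\big).$$
By (2.1) we have $|\mathcal S(\xi)|\le L:=C\eta^2E_0$. If $L\delta\le r_0$, then $\mathcal S$ maps the closed set $\{|\xi|\le L\}\subset L^2([0,\delta],\mathbb R^{6\gamma-6})$ into itself.

For $\xi,\zeta$ in this set we use (2.1), then Lemma 3.1 and Lemma 2.1(b):
$$\begin{aligned}\int_0^\delta|\mathcal S(\xi)-\mathcal S(\zeta)|^2&\le C\eta^4\int_0^\delta\Big[\|\pi_{u^\xi}-\pi_{u^\zeta}\|_{L^1}^2+E_0^2\Big(\int_0^t|\xi-\zeta|\Big)^2\Big]dt\\&\le C\eta^4E_0^2\int_0^\delta\Big(\int_0^t|\xi-\zeta|\Big)^2dt\\&\le C\eta^4E_0^2\,\delta^2\int_0^\delta|\xi-\zeta|^2 .\end{aligned}$$
So $\mathcal S$ is a contraction for small $\delta$ and has a unique fixed point.

Let $(u,g)$ be any weak solution with the same data. For a short time $g=g^\xi$ by Lemma 2.1(c), and then $u=u^\xi$ by Lemma 3.2. Hence $\xi=\mathcal S(\xi)$, and in particular $|\xi|\le L$. Thus $\xi$ is the fixed point on this shorter interval. ∎

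*Proof of Theorem 1.1: existence, uniqueness, (i) and (ii).* Consider two weak solutions with the same initial data. The set of times up to which they agree is closed by continuity and open by Lemma 4.1. Hence there is a unique maximal solution.

By (1.1b) we have $\frac12\langle\dot g,\pi_u\rangle_{L^2}=\eta^{-2}\|\dot g\|^2$. So (1.2) follows from Proposition 3.3 with $w=1$.

Pulling back a solution by a diffeomorphism of $M$ gives a solution for another action of $\Gamma$, and the time $\delta$ in Lemma 4.1 does not depend on the action. By Mumford's compactness theorem, for each $\varepsilon>0$ the region $\{\ell\ge\varepsilon\}$ of moduli space is covered by finitely many of the neighbourhoods of Lemma 2.1. Since the energy stays below $E_0$, a solution continues for a time $\delta(\varepsilon,\gamma,\eta,E_0)$ past any $t$ with $\ell(g(t))\ge\varepsilon$. This proves (ii). ∎

## 5. Long-time existence

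Let $(u,g)$ be the maximal solution. We estimate the length of one curve at a time.

**Proposition 5.1.** *Let $\sigma$ be simple and let $\alpha(\sigma)$ be $K$-tame. For every $\varepsilon>0$ there is $c=c(\varepsilon,K,\eta,E_0)>0$ such that*
$$\ell_\sigma(g(t))\ge c\,\min\{1,\ell_\sigma(g_0)\}^2e^{-(2+\varepsilon)t}\qquad\text{for all }t<T .$$

Whenever $\ell=\ell_\sigma\le\frac12$ we use the notation of Section 2. We lift maps to the strip $\theta\in\mathbb R$ and write $|u_s|=|u_*\partial_s|$ and $|u_\theta|=|u_*\partial_\theta|$. Put
$$V(s)=\int_0^1|u_\theta|^2\,d\theta .$$
For almost every $s$ and every $\theta$, the curve $u(s,\cdot)$ joins $u(s,\theta)$ to its image under $\alpha(\sigma)$, so
$$d\big(u(s,\theta),\alpha(\sigma)u(s,\theta)\big)\le V(s)^{1/2}.\tag{5.1}$$
If $\alpha(\sigma)$ moves every point by at least $1/K$, we integrate (5.1) over $\{\rho<2\ell\}$, whose $s$-length exceeds $2/\ell$. This gives
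$$\ell\ge(K^2E_0)^{-1}\qquad\text{whenever }\ell\le\tfrac12,\tag{5.2}$$
and the proposition follows. So we assume from now on that $F=\operatorname{Fix}\alpha(\sigma)$ is non-empty and that $d(x,F)\le K\,d(x,\alpha(\sigma)x)$.

Define the weight $w=(R^{-1}-1)_+^2$ on the collar and extend it by zero to $M$. It depends only on $s$, and on $\{R<1\}$ it satisfies
$$R^{-1}=\sqrt w+1,\qquad|\nabla w|\le2\sqrt w/R,\qquad|\partial_sw|\le2\sqrt w,\qquad w\rho^2\le1.\tag{5.3}$$
Let $\pi_{11},\pi_{12},\pi_{22}$ be the components of $\pi_u$ in the orthonormal frame $\rho^{-1}\partial_s,\rho^{-1}\partial_\theta$. The weighted energy and its angular part are
$$I=\int we\,dv,\qquad I_\theta=\int w\,\pi_{22}\,dv=\int wV\,ds .$$

**Lemma 5.2.** *Suppose that $u\in W$ satisfies $E(u,g)\le E(v,g)+S\,D(u,v)$ for all $v\in W$. Then*
$$I_\theta\le64K^2\big(E(u,g)+S^2\big).$$

*Proof.* We push each circle of the collar towards a fixed point of $\alpha(\sigma)$. Let $\Pi$ be the nearest point projection onto the closed convex set $F$, which is 1-Lipschitz. For almost every $\theta_0\in[0,1]$, the map $v(s,\theta)=\Pi(u(s,\theta_0))$ is a $\sigma$-equivariant Sobolev map on the strip, with
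$$|v_s|\le|u_s|(s,\theta_0),\qquad|v_\theta|=0 .$$
For $\theta\in[0,1]$ we have $d(u(s,\theta),u(s,\theta_0))\le V^{1/2}$. Together with (5.1) this gives
$$d(u,v)\le(1+K)V^{1/2}\le2KV^{1/2}.$$

For small $\lambda>0$ let $u_\lambda=(1-\lambda w)u+\lambda wv$ on the strip. Extend it equivariantly to the translates of the strip, and by $u$ elsewhere. Then $u_\lambda\in W$, and by (S4)
$$|\partial_\theta u_\lambda|\le(1-\lambda w)|u_\theta|,\qquad|\partial_su_\lambda|\le(1-\lambda w)|u_s|+\lambda w|v_s|+\lambda|\partial_sw|\,d(u,v).$$
By (5.3),
$$D(u,u_\lambda)=\lambda\Big(\iint w^2\rho^2d^2(u,v)\,ds\,d\theta\Big)^{1/2}\le2K\lambda I_\theta^{1/2}.$$
We insert $u_\lambda$ into the hypothesis, divide by $\lambda$ and let $\lambda\searrow0$. This gives
$$I_\theta\le\iint w|u_s|\big(|u_s|(s,\theta_0)-|u_s|\big)\,ds\,d\theta+\iint|\partial_sw|\,d(u,v)\,|u_s|\,ds\,d\theta+2KS\,I_\theta^{1/2}.$$
The second integral is at most $4K\,I_\theta^{1/2}(2E)^{1/2}$, by (5.3). The average of the first over $\theta_0$ is
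$$\int w\Big[\Big(\int_0^1|u_s|\,d\theta\Big)^2-\int_0^1|u_s|^2\,d\theta\Big]ds\le0 .$$
Hence $I_\theta^{1/2}\le2K\big(2(2E)^{1/2}+S\big)$, which implies the claim. ∎

*Proof of Proposition 5.1.* Let $[t_0,t_1]\subset[0,T)$ be an interval on which $\ell\le\frac12$. The weight $w$ is Lipschitz on $M\times[t_0,t_1]$, so (3.3) applies. We identify $I(t)$ with its absolutely continuous representative. In what follows $C$ is universal and $b=b(\dot g)$.

The tensor $\hat\pi$ is nonnegative, so $|j(\nabla w)|\le|\partial_tu|\,|\nabla w|\,(2e)^{1/2}$. By (5.3), on $\{R<1\}$,
$$-w|\partial_tu|^2-j(\nabla w)\le\frac{|\nabla w|^2}{2w}\,e\le2R^{-2}e\le\big((2+\varepsilon)w+C_\varepsilon\big)e .$$

Next, $\partial_tw=-2(w+\sqrt w)\,\partial_tR/R$. Lemma 2.2(a) gives $\sqrt w\,|b|\rho^{-2}\le|b|\rho^{-3}\le C\|\dot g\|(w+1)$. Hence Lemma 2.2(c) and (a) yield
$$\partial_tw=w\rho^{-2}\operatorname{Re}b+O\big(\|\dot g\|(w+1)\big),$$
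$$\langle\dot g,\pi_u\rangle=\rho^{-2}\big[\operatorname{Re}b\,(\pi_{11}-\pi_{22})-2\operatorname{Im}b\;\pi_{12}\big]+O(\|\dot g\|e).$$
As in [RT3], the radial energy cancels when these are combined:
$$(\partial_tw)e-\tfrac12w\langle\dot g,\pi_u\rangle=w\rho^{-2}\big[\operatorname{Re}b\;\pi_{22}+\operatorname{Im}b\;\pi_{12}\big]+O\big(\|\dot g\|(w+1)e\big).$$
Since $\pi_{22}^2+\pi_{12}^2\le2e\,\pi_{22}$ and $\rho\ge\ell$, we conclude that
$$\dot I\le(2+\varepsilon)I+C_\varepsilon E_0+C\|\dot g\|(I+E_0)+C|b|\ell^{-2}(I\,I_\theta)^{1/2}.\tag{5.4}$$

Lemma 2.2 and (1.1b) give two bounds for $b$, namely
$$|b|\le C\ell^{3/2}\|\dot g\|\qquad\text{and}\qquad|b|\le C\eta^2\ell^3(I+E_0).\tag{5.5}$$
Their geometric mean shows that $|b|\ell^{-2}\le C\eta\|\dot g\|^{1/2}(I+E_0)^{1/2}$. By (3.4) and Lemma 5.2 we also have $I_\theta\le64K^2(E_0+\|\partial_tu\|^2)$ for almost every $t$.

Put $\mathcal I=I+(1+C_\varepsilon)E_0$. Then (5.4) and Young's inequality give
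$$\begin{aligned}\frac d{dt}\log\mathcal I&\le2+\varepsilon+C\|\dot g\|+C\eta K\|\dot g\|^{1/2}\big(E_0^{1/2}+\|\partial_tu\|\big)\\&\le2+2\varepsilon+C_1\big(\|\partial_tu\|^2+\eta^{-2}\|\dot g\|^2\big).\end{aligned}$$
Here and below, $C_i$ depends only on $\varepsilon,K,\eta,E_0$. By (1.2), the integral of the last bracket is at most $E_0$. Moreover $I\le\ell^{-2}E_0$ almost everywhere, and hence everywhere by continuity. Therefore
$$\mathcal I(t)\le C_2\,\ell(t_0)^{-2}e^{(2+2\varepsilon)(t-t_0)}.$$
By Lemma 2.2(c) and (5.5),
$$\frac d{dt}\frac1\ell=\frac{\operatorname{Re}b}{2\ell^3}\le C\eta^2\mathcal I .$$
Integrating, we find $\ell(t_1)^{-1}\le C_3\,\ell(t_0)^{-2}e^{(2+2\varepsilon)t_1}$.

Given any $t_1$ with $\ell(t_1)<\frac12$, we take $t_0$ as small as possible. Then $t_0=0$ or $\ell(t_0)=\frac12$. The proposition follows after replacing $\varepsilon$ by $\varepsilon/2$. ∎

*Proof of Theorem 1.1 (iii) and (iv).* Suppose that $T<\infty$. By (1.2), $\int_0^T\|\dot g\|\,dt<\infty$. By Lemma 2.2, every simple $\sigma$ satisfies
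$$\Big|\frac d{dt}\sqrt{\ell_\sigma}\Big|\le C\|\dot g\|\qquad\text{while }\ell_\sigma\le\tfrac12 .$$
Choose $t_*$ so close to $T$ that $C\int_{t_*}^T\|\dot g\|<2^{-1/2}-\frac12$. Any simple geodesic that has length at most $\frac14$ at some time in $[t_*,T)$ then has length at most $\frac12$ at time $t_*$.

There are only finitely many such geodesics. By Proposition 5.1, the length of each is bounded away from zero on $[0,T)$. Since the systole is realised by a simple geodesic, this contradicts (ii) and proves (iii). Part (iv) is now immediate from Proposition 5.1. ∎

## 6. Asymptotic convergence

*Proof of Theorem 1.5.* The space $X$ is proper, and there is $K$ such that every non-trivial element of $G$ moves all points by at least $1/K$. Hence $T=\infty$. By (1.2) we can choose times $t_n\to\infty$ at which (1.1b) and Proposition 3.3(c) hold, and such that
$$S_n:=\|\partial_tu(t_n)\|\to0,\qquad\|\dot g(t_n)\|\to0 .$$

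After passing to a subsequence, the Deligne–Mumford compactness theorem provides $(\Sigma,h)$ and $f_n$ with $g_n:=f_n^*g(t_n)\to h$ smoothly locally, see [Hu] or the appendix of [RTZ]. It also shows that for each $\delta>0$ there is a compact subset of $\Sigma$ whose image under $f_n$ contains the $\delta$-thick part of $(M,g(t_n))$ for all large $n$. By (5.2), all sufficiently short simple geodesics belong to $\ker\alpha$. This proves (i).

*Step 1: the Hopf differential.* The uniform Poincaré estimate of [RT2] states that
$$\|k-P_gk\|_{L^1}\le C(\gamma)\|\operatorname{div}_gk\|_{L^1}$$
for every $g\in\mathcal M_{-1}$ and every trace-free symmetric $C^1$ tensor $k$. By mollification it extends to tensors $k\in L^1$ with $\operatorname{div}k\in L^1$.

For $k=k(u(t_n),g(t_n))$ we have $\|\operatorname{div}k\|_{L^1}=\|j\|_{L^1}\le S_n(2E_0)^{1/2}$ and $P_gk=2\eta^{-2}\dot g$. Therefore
$$\|k(u(t_n),g(t_n))\|_{L^1}\to0.\tag{6.1}$$

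*Step 2: compactness.* Let $\Sigma'$ be a component of $\Sigma$, and lift $f_n$ to a map $\tilde f_n$ from its universal cover into $\tilde M$. This is a diffeomorphism onto a component of the complement of the lifted geodesics, and the stabiliser of that component is $(f_n)_*\pi_1(\Sigma')$.

Fix $x_0\in X$. By the Poincaré inequality and cocompactness there are $a_n\in G$ such that the maps $u_n=a_n\,u(t_n)\circ\tilde f_n$ have $d(u_n,x_0)$ bounded in $L^2_{loc}$. By (S2), a subsequence converges in $L^2_{loc}$ to a map $u_\infty$ of energy at most $E_0$ on $\Sigma'$.

Each $u_n$ is equivariant for a homomorphism $\alpha_n:\pi_1(\Sigma')\to G$. The $L^2_{loc}$ bound shows that $d(x_0,\alpha_n(\beta)x_0)$ is bounded for each generator $\beta$. As the action is proper, we may assume that $\alpha_n=\alpha_\infty$ does not depend on $n$.

Let $v$ be an $\alpha_\infty$-equivariant map of finite energy on $\Sigma'$, and let $\chi:\Sigma'\to[0,1]$ be Lipschitz with compact support. Transported back to $\tilde M$ and extended equivariantly, the map $(1-\chi)u_n+\chi v$ is admissible in (3.4). Write $d_n=d(u_n,v)$. Then (S4) gives, with all quantities computed in the metric $g_n$,
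$$\int\chi\,e(u_n)+\int\chi(1-\chi)\,q(u_n,v)\le\int\chi\,e(v)+S_n\|\chi d_n\|+C\big(\|d_n\nabla\chi\|+\|d_n\nabla\chi\|^2\big).\tag{6.2}$$
For large $n$, the constant $C$ depends only on $E_0$ and the energy of $v$.

Take $v=u_\infty$. The error terms in (6.2) tend to zero, so by lower semicontinuity $\int\chi(1-\chi)\,q(u_n,u_\infty)\to0$. We can choose $\chi=\frac12$ on any given compact set. Hence (3.2) yields $\pi_{u_n}\to\pi_{u_\infty}$ in $L^1_{loc}$. This proves (ii), and (6.1) shows that $u_\infty$ is weakly conformal.

*Step 3: harmonicity.* By (i), $\alpha_\infty$ is trivial on the loops around the punctures. So it factors through the fundamental group of the closed surface $\hat\Sigma'$. As points have zero capacity, $u_\infty$ defines an equivariant Sobolev map on the universal cover of $\hat\Sigma'$.

Let $v$ be another such map. Then $d_\infty=d(u_\infty,v)$ lies in $W^{1,2}(\hat\Sigma')$. By Hardy's inequality, $d_\infty/(|z|\log|z|)$ is square integrable near each puncture $z=0$.

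Let $\chi_\delta$ be the logarithmic cut-off function that rises from $0$ at $|z|=\delta^2$ to $1$ at $|z|=\delta$ around each puncture. Then $|\nabla\chi_\delta|\le2/(|z|\,|\log|z||)$, and so $\|d_\infty\nabla\chi_\delta\|\to0$ as $\delta\to0$. In (6.2) we let first $n\to\infty$ and then $\delta\to0$, and obtain $E(u_\infty)\le E(v)$.

Thus $u_\infty$ minimises energy among equivariant maps. Local minimisers with CAT(0) targets are locally Lipschitz [KS, Theorem 2.4.6], so (iii) follows.

*Step 4: the energy.* For small $\delta$, the $\delta$-thin part of $(M,g(t_n))$ is contained in at most $3\gamma-3$ sets $\{R<2\sinh\delta\}$. These belong to simple elements of $\ker\alpha$, so Lemma 5.2 applies to them with $K=1$. On these sets $w\ge c\delta^{-2}$ and $e\le\pi_{22}+|k|$. The energy of $u(t_n)$ on the $\delta$-thin part is therefore at most
$$C(\gamma)\,\delta^2(E_0+S_n^2)+\|k(u(t_n),g(t_n))\|_{L^1}.$$
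On the $\delta$-thick part we use (ii). Together with (6.1), this gives
$$E(u_\infty,h)\le\lim_{n\to\infty}E(u(t_n),g(t_n))\le E(u_\infty,h)+C(\gamma)\,\delta^2E_0 .$$
Since $\delta$ is arbitrary and the energy is monotone, the limit in (iv) follows. Energy and area agree for weakly conformal maps. ∎

## A. Appendix: Sobolev maps

We state the facts from [KS] that were used above. The domain is $\tilde M$ or its product with an interval, and maps are measurable with separable range.

**(S1)** The pull-back tensor $\pi_u$ is nonnegative, does not depend on the domain metric, and is natural under diffeomorphisms. Write $|u_*Z|^2=\pi_u(Z,Z)$. If $\psi_\varepsilon$ is a smooth family of diffeomorphisms with $\psi_0=\mathrm{id}$ and initial velocity $Z$, then
$$\varepsilon^{-1}d(u\circ\psi_\varepsilon,u)\to|u_*Z|\quad\text{in }L^2_{loc}\qquad\text{as }\varepsilon\searrow0 .$$
For the flow of $Z$, see [KS, §§1.8, 1.9 and 2.3]. A general family differs from the flow by $O(\varepsilon^2)$. The difference is negligible because, locally and outside a null set,
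$$d(u(p),u(p'))\le|p-p'|\,\big(m(p)+m(p')\big)$$
for some $m\in L^2_{loc}$, see [HKST]. The convergence also shows that $t\mapsto\pi_{u(t)}$ is measurable along $D$-continuous curves in $W$.

**(S2)** The locally square integrable equivariant maps form a complete CAT(0) space with respect to $D$, and its geodesics are the pointwise ones. The energy, also with a continuous nonnegative weight, is lower semicontinuous under $L^2$ convergence [KS, Theorem 1.6.1]. If $X$ is proper, sequences that are locally bounded in $L^2$ and in energy subconverge in $L^2_{loc}$ [KS, Theorem 1.13].

**(S3)** A locally square integrable map is Sobolev if and only if its difference quotients in the coordinate directions are locally bounded in $L^2$. It is then absolutely continuous on almost every coordinate line, with speed $|u_*\partial_i|$ [KS, §§1.8 and 1.9].

**(S4)** Let $\chi$ be a Lipschitz function with values in $[0,1]$. We write $(1-\chi)u+\chi v$ for the point at fraction $\chi$ of the geodesic from $u$ to $v$. If $u$ and $v$ are Sobolev maps, so is this map, and
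$$\big|\big((1-\chi)u+\chi v\big)_*Z\big|\le(1-\chi)|u_*Z|+\chi|v_*Z|+|Z\chi|\,d(u,v).$$
This follows from the convexity of $d$, together with (S1) and (S3).
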